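\documentclass{amsart}
\usepackage{amsmath, amssymb}

\def\acl{\operatorname{acl}}
\def\dcl{\operatorname{dcl}}
\def\tp{\operatorname{tp}}
\def\loc{\operatorname{loc}}
\def\RM{\operatorname{RM}}
\def\ord{\operatorname{ord}}
\def\SL{\operatorname{SL}}
\def\SU{\operatorname{SU}}
\def\Ad{\operatorname{Ad}}
\def\alg{\operatorname{alg}}
\def\ccm{\operatorname{CCM}}
\def\dcf{\operatorname{DCF}_0}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\C{\mathcal{C}}
\def\U{\mathcal{U}}
\def\Gm{\mathbb{G}_{\mathrm m}}
\def\Ga{\mathbb{G}_{\mathrm a}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

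\begin{document}

\title{Minimal types of large Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a nonalgebraic stationary type of finite order in the theory of differentially closed fields of characteristic zero.
The possible values of its Lascar rank, Morley rank and order are determined: apart from $U(p)\leq\RM(p)\leq\ord(p)$, the only constraint is that a minimal type of order $n\geq 2$ has Morley rank less than $n$.
In particular a minimal type need not be strongly minimal, and can have any finite positive Morley rank.
The main tool is a theorem on time changes: every algebraic vector field without rational first integrals has a rational multiple whose generic type is minimal.
Minimal types of arbitrarily large Morley rank are also constructed in the theory of compact complex manifolds, using arithmetic quotients of $\SL_n(\CC)$.
\end{abstract}

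\maketitle
\tableofcontents

\section{Introduction}

\noindent
Types of finite rank in a stable theory are assembled from \emph{minimal} types, the stationary types of $U$-rank $1$.
Moosa and Pillay~\cite{mp} studied this decomposition in terms of fibrations, with the theories $\ccm$ of compact complex manifolds and $\dcf$ of differentially closed fields in view.
They showed that a type with no proper fibrations is either almost internal to the projective line (respectively the constants), or interalgebraic with a power of a minimal type.
What is not algebraic geometry in these two theories is thus governed by the minimal types.

Minimality of the generic type of a variety $X$ says that no definable family of infinite proper subvarieties sweeps out $X$.
Having Morley rank $1$, that is \emph{strong} minimality, says that all the infinite proper subvarieties lie in a single proper closed set.
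Does the first condition imply the second?
For hypersurfaces the corresponding statement is true, by the finiteness theorems of Krasnov~\cite{krasnov} in $\ccm$ and of Jouanolou and Hrushovski in $\dcf$ (see~\cite{fm}).
So the question is whether, for minimal $X$, those theorems persist in higher codimension.

It is known that Lascar and Morley rank can differ.
In $\dcf$ this was shown by Hrushovski and Scanlon~\cite{hs}, answering a question of Poizat.
The two ranks agree in order two~\cite{fm} but not in order three~\cite{freitag}.
In $\ccm$ an example was given by Pillay and Scanlon~\cite{ps}.
These examples are total spaces of families in which the rank of the fibre jumps infinitely often, so they have proper fibrations and are not minimal.
With two commuting derivations, Kowalski~\cite{kowalski} has recently found a minimal type of Morley rank $\omega$.
That cannot happen in $\dcf$ or $\ccm$, and we know of no earlier minimal type of Morley rank greater than $1$ in either theory.

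We show that the answer is negative in both.
In $\dcf$ we determine all the relations between the two ranks and the order (Theorem~\ref{geography}):
\begin{itemize}
\item[(1)]
\emph{Positive integers $u,r,n$ are the $U$-rank, Morley rank and order of a stationary type in $\dcf$ if and only if $u\leq r\leq n$ and it is not the case that $u=1$ and $r=n\geq 2$.}
\end{itemize}
All these triples are realised by autonomous equations over $\QQ^{\alg}$.
In particular there are minimal types of every finite positive Morley rank.
Example~\ref{explicit} gives explicit equations for one of order $3$ and Morley rank $2$.

The difficulty is to keep many subvarieties while destroying every fibration.
We do it by multiplying a vector field by a rational function.
This reparametrises the trajectories, and so on a Zariski open set it has no effect on the invariant subvarieties over the constants.
Its effect on forking is drastic (Theorem~\ref{timechange}):
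\begin{itemize}
\item[(2)]
\emph{Every rational vector field without nonconstant rational first integrals, on a variety of dimension at least $2$, has a rational multiple whose generic type is minimal and geometrically trivial.}
\end{itemize}
So every algebraic foliation by curves without first integrals is the phase portrait of a trivial minimal type.
We apply~(2) to foliations coming from Manin kernels, whose torsion points give a dense set of algebraic leaves.
That feature of Manin kernels was used in~\cite{bllm} to refute the Poisson Dixmier--Moeglin equivalence.
The strategy of proving minimality by excluding invariant foliations and then appealing to~\cite{mp} is Jaoui's~\cite{jaoui}, who used it for generic vector fields.
Here the foliation is prescribed, and the obstruction to a fibration is a residue, in the spirit of Rosenlicht's work~\cite{rosenlicht} in order one.
The use of time changes to destroy factors of a flow is classical in ergodic theory.

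In $\ccm$ we instead twist a compact quotient of $\SL_n(\CC)$ by a unitary Galois conjugate of the lattice, and obtain (Theorem~\ref{ccmtheorem}):
\begin{itemize}
\item[(3)]
\emph{For each $n\geq 2$ there is a compact complex manifold of dimension $n^2-1$ whose generic type is minimal and has Morley rank at least $n$.}
\end{itemize}
These manifolds are not K\"ahler.
The K\"ahler case is a question of Campana, which we do not settle; see Section~\ref{aside}.

\bigskip
\section{No Fibrations on Finite Covers}
\label{general}

\noindent
In this section we work in a saturated model of either $\dcf$ or $\ccm$, and $\PP$ denotes the field of constants or the projective line accordingly.
Both theories are totally transcendental and eliminate quantifiers and imaginaries.
In both, every non locally modular minimal type is nonorthogonal to $\PP$; see~\cite{pz,pillay02}.
Our notation follows~\cite{pillay96}.

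\begin{fact}[Proposition~2.3 of~\cite{mp}]
\label{mpfact}
Let $p=\tp(a/A)$ be stationary of finite $U$-rank, and assume that $a\in\acl(Ac)$ for every $c\in\dcl(Aa)\setminus\acl(A)$.
Then $p$ is almost internal to a non locally modular minimal type, or $a$ is interalgebraic over $A$ with a tuple of independent realisations of a locally modular minimal type over $A$.
\end{fact}

Asking the same of finite covers gives a test for minimality.

\begin{corollary}
\label{criterion}
Let $A=\acl(A)$ and let $p=\tp(a/A)$ be nonalgebraic of finite $U$-rank.
If $a\in\acl(Ac)$ for every $c\in\acl(Aa)\setminus A$, then $p$ is minimal or almost $\PP$-internal.
\end{corollary}

\begin{proof}
In the first case of Fact~\ref{mpfact}, $p$ is almost $\PP$-internal.
In the second, the hypothesis makes $a$ interalgebraic with the first entry of the tuple.
\end{proof}

For computing Morley rank we use the following standard observations.

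\begin{lemma}
\label{rm}
Let $m\geq 0$ be an integer.
\begin{itemize}
\item[(i)]
If every formula of $p\in S(A)$ belongs to some $q\in S(A)$ with $q\neq p$ and $\RM(q)\geq m$, then $\RM(p)\geq m+1$.
\item[(ii)]
If all but finitely many global types in a definable set $S$ have Morley rank at most $m$, then $\RM(S)\leq m+1$.
\item[(iii)]
If $f:S\to D$ is definable, $\RM(D)=m$, and every fibre has Morley rank at most $1$, then $\RM(S)\leq m+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Part~(i) holds because $p$ is isolated among the types over $A$ of Morley rank at least $\RM(p)$.
Part~(ii) follows from the definition of Morley rank.
We prove~(iii) by induction on $m$, and may assume that $D$ has degree one.
Let $x$ realise a global type in $S$.
If $f(x)$ is not generic in $D$, the type has rank at most $m$ by induction.
The same bound holds if $x$ is algebraic over the model together with $f(x)$.
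Only finitely many types remain, since the generic fibre has finite Morley degree.
Now apply~(ii).
\end{proof}

\bigskip
\section{Changing Time}
\label{time}

\noindent
Fix a saturated $(\U,\delta)\models\dcf$ with constant field $\C$.
The \emph{order} of $\tp(a/L)$, for a differential field $L$, is the transcendence degree of $L\langle a\rangle$ over $L$.
When it is finite we have $U\leq\RM\leq\ord$.

Let $X$ be an irreducible variety over a small algebraically closed $k\subset\C$, and let $\partial$ be a rational vector field on $X$, that is, a $k$-linear derivation of $k(X)$.
We freely shrink $X$ so that $\partial$ is regular, and write
$$X^\partial:=\{x\in X(\U):\delta x=\partial(x)\}.$$
Taking Zariski loci identifies the types over $k$ in $X^\partial$ with the irreducible $\partial$-invariant subvarieties of $X$ over $k$, and order becomes dimension.
The type corresponding to $X$ itself is the \emph{generic type of $\partial$}.
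A \emph{first integral} is a rational function killed by~$\partial$.
We say that $\partial$ has \emph{no first integrals} if these are all constant.
This is preserved by extension of the constant field, and means that a realisation of the generic type is Zariski generic in $X$ over all of $\C$.
A \emph{time change} of $\partial$ is a vector field $h^{-1}\partial$, with $h$ a nonzero rational function.

We use two known facts about types over the constants.

\begin{fact}
\label{autonomous}
Let $\tp(a/k)$ be the generic type of a vector field with no first integrals.
\begin{itemize}
\item[(i)]
If it is almost $\C$-internal, then $a$ is interalgebraic over $k$ with a generic solution of a translation-invariant vector field on a connected commutative algebraic group over $k$.
\item[(ii)]
If it is minimal and orthogonal to $\C$, then it is geometrically trivial.
\end{itemize}
\end{fact}

For~(i) see~\cite{fjm,jm}.
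It comes from Kolchin's theory~\cite[Chapter~VI]{kolchin}: a strongly normal extension of $k$ is the function field of an algebraic group with an invariant vector field, the absence of first integrals forces the group to be commutative, and the intermediate differential fields correspond to its quotients.
Part~(ii) follows from the Hrushovski--Sokolovi\'c classification; see~\cite{hi,fjm}.

Until Theorem~\ref{timechange}, assume that $n:=\dim X\geq 2$, that $\partial$ has no first integrals, and that $t\in k(X)$ satisfies $\partial t=1$.
Put
$$K:=\C(X)^{\alg},\qquad N:=\Omega_{K/\C(t)}.$$
The constant field of $(K,\partial)$ is $\C$.
We write $d':K\to N$ for the relative differential.
The formula
$$\nabla(f\,d'g)=(\partial f)\,d'g+f\,d'(\partial g)$$
makes $N$ a differential module of dimension $n-1$ over $(K,\partial)$.

\begin{definition}
An element $h\in K$ is \emph{nonsplit} if $d'h\notin\nabla N+N'$ for every proper differential submodule $N'$ of $N$.
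\end{definition}

This depends only on $(K,\partial,t)$ and on $d'h$.
In particular it is unaffected by adding to $h$ an element of $\C(t)^{\alg}$.

\begin{proposition}
\label{nonsplitminimal}
If $h\in k(X)$ is nonsplit then the generic type of $\xi:=h^{-1}\partial$ is minimal and orthogonal to $\C$.
\end{proposition}

\begin{proof}
Let $\Omega:=\Omega_{K/\C}$, and write $\iota$ for contraction and $L$ for the Lie derivative.
We identify $N$ with the kernel of $\iota_\partial$ in $\Omega$.
Then $\Omega=N\oplus K\,dt$ and $d'g=dg-(\partial g)\,dt$.
For $\eta\in N$, Cartan's formula gives
$$\nabla\eta=L_\partial\eta=\iota_\partial d\eta,\qquad L_\xi\eta=h^{-1}\nabla\eta.$$
So a subspace of $N$ is stable under $L_\xi$ if and only if it is a differential submodule.
Any $\omega\in\Omega$ with $\iota_\xi\omega=1$ can be written $\omega=h\,dt+\eta$ with $\eta\in N$, and then
\begin{equation}
\label{key}
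h\,L_\xi\omega=\iota_\partial(dh\wedge dt+d\eta)=\nabla\eta-d'h.
\end{equation}

We verify the hypothesis of Corollary~\ref{criterion}.
If it fails, there is a $\xi$-stable field $k\subset E\subset k(X)^{\alg}$ of transcendence degree $m$ over $k$, with $0<m<n$.
The $K$-span $V$ of $dE$ in $\Omega$ has dimension $m$ and is stable under $L_\xi$.
It is not contained in $N$, as there are no first integrals.
Hence $N':=V\cap N$ is a submodule of dimension $m-1<n-1$, and there is $\omega\in V$ with $\iota_\xi\omega=1$.
By~\eqref{key}, $\nabla\eta-d'h\in N'$.
This contradicts $h$ being nonsplit.

It remains to exclude almost $\C$-internality, which will also give orthogonality to $\C$.
In that case Fact~\ref{autonomous}(i) makes $k(X)^{\alg}$ the algebraic closure of the function field of a commutative group on which $\xi$ is a nonzero invariant vector field.
Take an invariant $1$-form $\omega$ with $\iota_\xi\omega=1$.
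Then $L_\xi\omega=0$, so $d'h\in\nabla N$ by~\eqref{key}.
As $N\neq 0$, this is again a contradiction.
\end{proof}

Nonsplit functions are obtained by prescribing enough simple poles.

\begin{lemma}
\label{poles}
Let $g_1,\dots,g_{n-1}\in\C(X)$ be a transcendence basis over $\C(t)$.
There are a finite set $\Sigma\subset\C$ and an integer $m$ with the following property.
If $C_1,\dots,C_{n-1}$ are disjoint finite subsets of $\C\setminus\Sigma$, each with at least $m$ elements, then
$$h:=\sum_{i=1}^{n-1}\sum_{c\in C_i}\frac{g_i}{t-c}$$
is nonsplit.
\end{lemma}

\begin{proof}
Up to isomorphism $N$ has finitely many simple quotients $Q$.
For each of them, the homomorphisms of differential modules $\pi:N\to Q$ form a finite-dimensional $\C$-vector space.
Fix a basis of each $Q$.
The coordinates of all the vectors $\pi(d'g_i)$ then lie in one finite-dimensional $\C$-subspace $B$ of $K$.

Choose a finite extension $K_1$ of $\C(X)$ containing $B$ and the entries of the connection matrices of the modules $Q$.
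Choose a smooth affine model $X_1$ of $K_1$ on which these functions, $t$, and $\partial$ are regular.
Let $\Sigma:=\C\setminus t(X_1)$.
As $B$ is finite-dimensional, there is $m$ such that no nonzero element of $B$ vanishes on $m$ distinct prime divisors of $X_1$.
For $c\notin\Sigma$, fix a component $D_c$ of the divisor $t=c$.
Its local ring is stable under $\partial$, and $t-c$ is a uniformiser because $\partial(t-c)=1$.

Suppose $h$ is not nonsplit.
Enlarging $N'$ to a maximal submodule, we get a nonzero $\pi:N\to Q$ and $s\in Q$ with
$$\nabla s=\pi(d'h)=\sum_{i=1}^{n-1}\sum_{c\in C_i}\frac{\pi(d'g_i)}{t-c}.$$
Averaging over Galois conjugates, we may take the coordinates of $s$ in $K_1$.
Let $c\in C_i$.
If $s$ had a pole of order $\ell\geq 1$ along $D_c$, then $\nabla s$ would have one of order $\ell+1\geq 2$, whereas the right-hand side has at most a simple pole.
So $s$ and $\nabla s$ are regular along $D_c$.
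As the sets $C_i$ are disjoint, $\pi(d'g_i)$ must vanish on $D_c$.
This holds for at least $m$ values of $c$, so $\pi(d'g_i)=0$.
The $d'g_i$ span $N$, and therefore $\pi=0$, a contradiction.
\end{proof}

\begin{theorem}
\label{timechange}
Let $X$ be a geometrically irreducible variety of dimension at least $2$ over a small field $F\subset\C$, and let $\partial$ be a rational vector field over $F$ with no first integrals.
Then some time change of $\partial$ over $F$ has a generic type that is minimal and geometrically trivial.
\end{theorem}

\begin{proof}
Take a transcendence basis $t,g_1,\dots,g_{n-1}$ of $F(X)$ over $F$.
Then $\partial t\neq 0$, and after a first time change $\partial t=1$.
Apply Lemma~\ref{poles} with sets $C_i$ of integers, and then Proposition~\ref{nonsplitminimal} and Fact~\ref{autonomous}(ii) with $k=F^{\alg}$.
\end{proof}

\begin{corollary}
\label{leastrank}
Let $\partial\neq 0$ be a rational vector field over $k$ whose field $F$ of first integrals has transcendence degree $m$ over $k$.
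Then some time change of $\partial$ over $k$ has generic type of $U$-rank $m+1$.
\end{corollary}

\begin{proof}
The field $F$ is algebraically closed in $k(X)$.
Embed it in $\C$, and regard $k(X)$ as the function field of a geometrically irreducible variety over $F$.
After a time change the generic type over $F$ is minimal, by Theorem~\ref{timechange} or because it has order one.
The Lascar inequalities give the result.
\end{proof}

\bigskip
\section{Consequences for $\dcf$}
\label{dcf-section}

\noindent
We begin with the one constraint in~(1).
It rests on the Jouanolou--Hrushovski theorem, in the form given in~\cite{fm}: if $X$ is an irreducible $\delta$-variety of order $n$ over a finitely generated differential field $F$, and $F\langle X\rangle$ has no constants transcendental over $F$, then $X$ has only finitely many irreducible $\delta$-subvarieties of order $n-1$ over~$F$.

\begin{proposition}
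\label{constraint}
A minimal type of order $n\geq 2$ has Morley rank at most $n-1$.
\end{proposition}

\begin{proof}
We may take the type to be $p=\tp(a/F)$ with $F$ finitely generated.
A constant of $F\langle a\rangle$ transcendental over $F$ would be interalgebraic with $a$, forcing $n=1$.
So the theorem just quoted applies to the Kolchin locus of $a$.
It gives a formula of $p$ in which every other type over $F$ has order at most $n-2$.
A global type in that formula is the nonforking extension of $p$, or is algebraic, or has order at most $n-2$.
Apply Lemma~\ref{rm}(ii).
\end{proof}

For the rest of the section $k=\QQ^{\alg}$.
The following lower bound survives time changes.

\begin{lemma}
\label{lower}
Suppose that $(X,\partial)$ has a family of proper irreducible invariant subvarieties over $k$ with Zariski dense union, each of dimension greater than $m$ and each carrying $m$ algebraically independent first integrals.
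Then the generic type of any time change of $\partial$ over $k$ has Morley rank at least $m+2$.
\end{lemma}

\begin{proof}
Let $\xi=h^{-1}\partial$.
Any formula of the generic type holds on $X_0^\xi$, for some nonempty open $X_0$ on which $\partial$, $h$ and $h^{-1}$ are regular.
Some member $Z$ of the family meets $X_0$.
It is $\xi$-invariant, with the same first integrals.
A generic point of $Z^\xi$ defines $m$ independent constants and is not algebraic over them, so its $U$-rank is at least $m+1$.
Apply Lemma~\ref{rm}(i).
\end{proof}

We need vector fields without first integrals having such a family in codimension two.
Fix $t\in\U$ with $\delta t=1$, and let $E$ be the Legendre curve $v^2=x(x-1)(x-t)$.
Its Manin kernel $E^\sharp$ is the Kolchin closure of its torsion.
Let $e\geq 0$, put $T:=\Gm^e$, and choose $\mathbb Z$-linearly independent $z_1,\dots,z_e\in E(k(t)^{\alg})$.
Since $E$ is its own dual, these points define an extension $G$ of $E$ by $T$.
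Let $\widetilde E$ be the universal vector extension of $E$, a non-split extension by $\Ga$.
Then $\widetilde G:=G\times_E\widetilde E$ is the universal vector extension of $G$.
It has dimension $e+2$ and is defined over a finite extension $F_0$ of $k(t)$.

\begin{fact}
\label{manin}
\begin{itemize}
\item[(i)]
$E^\sharp$ is strongly minimal, of order $2$, and orthogonal to $\C$; see~\cite{marker}.
Its points over $k(t)^{\alg}$ are torsion, by Manin's theorem of the kernel~\cite{manin63}.
\item[(ii)]
$\widetilde G$ has a unique structure of algebraic $D$-group over $F_0$; see~\cite[\S 3]{bp}.
The kernel $\Lambda$ of the associated logarithmic derivative $\widetilde G\to\operatorname{Lie}\widetilde G$ is a connected, Zariski dense, definable subgroup.
For $a\in\Lambda$ and any differential field $L\supseteq F_0$ we have $L\langle a\rangle=L(a)$.
\end{itemize}
\end{fact}

\begin{lemma}
\label{group}
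\begin{itemize}
\item[(i)]
The torsion of $\widetilde G$ lies in $\Lambda$ and is Zariski dense in $\widetilde G$.
\item[(ii)]
The generic type of $\Lambda$ is orthogonal to $\C$.
\item[(iii)]
Every $a\in\Lambda$ is either generic over $F_0$ or in $\tau+T(\C)$ for a torsion point $\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that an algebraic subgroup $H\leq\widetilde G$ mapping onto $E$ is all of $\widetilde G$.
It maps onto $\widetilde E$, as that extension does not split.
If $H$ did not contain $T$, then $H\cap T$ would be killed by a nonzero character $\chi=(\chi_1,\dots,\chi_e)$.
We would get a homomorphism over $E$ from $\widetilde E\cong H/(H\cap T)$ to the push-out $\chi_*G$.
It kills $\Ga$ and so splits $\chi_*G$.
This says that $\sum\chi_iz_i=0$, which is false.

Applying this to the Zariski closure of the torsion gives density in~(i).
The torsion lies in $\Lambda$ because $\operatorname{Lie}\widetilde G$ is torsion-free.

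It follows that $\Lambda$ contains $T(\C)$, the Kolchin closure of the torsion of $T$, and that the image of $\Lambda$ in $E$ contains $E^\sharp$.
Now $\Lambda$ is connected of order $e+2$.
Comparing orders, the image equals $E^\sharp$, and $T(\C)$ has finite index in the kernel.
As $(T\times\Ga)/T(\C)$ is torsion-free, we have an exact sequence
$$0\longrightarrow T(\C)\longrightarrow\Lambda\longrightarrow E^\sharp\longrightarrow 0.$$

If~(ii) failed, $\Lambda$ would have an infinite $\C$-internal quotient $\Lambda/\Delta$, by Hrushovski's theorem on groups whose generic type is not foreign to a given set (see~\cite[Chapter~2]{poizat}).
By Fact~\ref{manin}(i), $\Delta$ maps onto $E^\sharp$.
The Zariski closure of $\Delta$ then maps onto $E$, but its dimension is the order of $\Delta$, which is less than $e+2$.
This contradicts the first paragraph.

For~(iii), let $b$ be the image of $a$ in $E^\sharp$.
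If $b$ is algebraic over $F_0$ then it is torsion.
It lifts to a torsion point $\tau$, and $a\in\tau+T(\C)$.
Otherwise, take $z\in T(\C)$ generic over $F_0(a)$.
Then $a+z$ has order $e+2$, so it is generic in $\Lambda$.
By~(ii) it is independent from $z$, and hence $a=(a+z)-z$ is generic.
\end{proof}

Now regard $t$ as a coordinate.
Let $Y$ be a smooth variety over $k$, fibred over a curve with function field $F_0$, whose generic fibre is an open subset of $\widetilde G$.
So $\dim Y=e+3$.
The $D$-structure is a vector field $\partial$ on $Y$, which we may assume regular, with $\partial t=1$.
Every point of $Y^\partial$ is conjugate over $k$ to one given by an element of $\Lambda$.

For each torsion point $\tau$ such that $\tau+T$ meets $Y$, let $Y_\tau$ be the Zariski closure over $k$ of this intersection.
The $Y_\tau$ are irreducible invariant subvarieties of dimension $e+1$, and their union is Zariski dense.
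Multiplication by the order of $\tau$ gives a dominant rational map
$$\phi_\tau:Y_\tau\to T$$
whose $e$ coordinates are first integrals.
Away from finitely many values of $t$, the map $(t,\phi_\tau)$ is regular and has finite fibres.

\begin{theorem}
\label{geography}
For positive integers $u,r,n$ the following are equivalent:
\begin{itemize}
\item[(i)]
some stationary type in $\dcf$ has $U$-rank $u$, Morley rank $r$ and order $n$;
\item[(ii)]
the generic type of some vector field over $\QQ^{\alg}$ has these invariants;
\item[(iii)]
$u\leq r\leq n$, and if $u=1$ and $n\geq 2$ then $r<n$.
\end{itemize}
In particular, for $1\leq r<n$ there is a trivial minimal type of order $n$ and Morley rank $r$.
\end{theorem}

\begin{proof}
Clearly~(ii) implies~(i), and~(i) implies~(iii) by Proposition~\ref{constraint}.
Assume~(iii).

Suppose first that $r=n$.
If $u=n$, take the zero vector field on $\mathbb A^n$.
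Otherwise $2\leq u<n$.
On $\mathbb A^{u-1}\times\Gm^{n-u+1}$, with coordinates $c_1,\dots,c_{u-1}$ and $x_1,\dots,x_{n-u+1}$, consider
$$\sum_i c_1^{\,i}\,x_i\frac{\partial}{\partial x_i}.$$
The powers of $c_1$ are $\QQ$-linearly independent, so the field of first integrals is $k(c_1,\dots,c_{u-1})$.
By Corollary~\ref{leastrank} some time change has generic type of $U$-rank~$u$.
For each positive integer $\ell$, the invariant hypersurface $c_1=\ell$ carries the $n-2$ independent first integrals $c_2,\dots,c_{u-1}$ and $x_i/x_1^{\ell^{i-1}}$ for $i\geq 2$.
By Lemma~\ref{lower} the Morley rank is $n$.

From now on $r<n$.
Put $s:=u-1$, $r_0:=r-s$ and $n_0:=n-s$, so that $1\leq r_0<n_0$.
If $r_0\geq 2$, let $(Y,\partial)$ be as above with $e=r_0-2$.
If $r_0=1$, let $Y$ be the $t$-line with $\partial=d/dt$; there are then no subvarieties $Y_\tau$.
In both cases $j:=n_0-\dim Y\geq 0$.
Let $W:=\Gm^j$, and extend $\partial$ to $X:=Y\times W$ by $\partial w_i=\lambda_iw_i$, where $\lambda_1,\dots,\lambda_j\in k$ are $\QQ$-linearly independent.

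For any $(y,w)\in X^\partial$, the $w_i$ are algebraically independent over $\C(t(y))$ by the Kolchin--Ostrowski theorem, and $\tp(w/k)$ is $\C$-internal.
Parts~(ii) and~(iii) of Lemma~\ref{group} therefore give the following alternative:
\begin{itemize}
\item[($*$)]
either $(y,w)$ is Zariski generic in $X$ over $\C$, or $y$ lies in some $Y_\tau$ and is algebraic over $\C(t(y))$.
\end{itemize}
When $r_0=1$ the first case always holds.
In particular $\partial$ has no first integrals on $X$.

Take a transcendence basis of $k(Y)$ over $k(t)$ and adjoin $w_1,\dots,w_j$.
Lemma~\ref{poles}, with sets $C_i$ of integers, gives a nonsplit function
$$h=h_1+h_2,\qquad h_1\in k(Y),\quad h_2\in k(t,w),$$
where $h_2$ collects the terms involving the $w_i$.
If $j\geq 1$, we choose the sets $C_i$ so as also to satisfy the lemma for $\mathbb A^1\times W$.
Thus $h_2$ is nonsplit in $\C(t,w)^{\alg}$.
Shrink $X$ so that $h_1$, $h_2$ and $h^{-1}$ are regular.
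Put $\xi:=h^{-1}\partial$ and $S:=X^\xi$, and let $p$ be the generic type of $\xi$.
By Proposition~\ref{nonsplitminimal}, $p$ is minimal and orthogonal to $\C$, hence trivial.

\begin{claim}
\label{special}
Every $x\in S$ that does not realise $p$ lies in one of the sets $S_\tau:=S\cap(Y_\tau\times W)$.
The fibres of $\phi_\tau:S_\tau\to T(\C)$ have Morley rank at most $1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{special}]
Let $Z\subsetneq X$ be the Zariski locus of $x$ over $\C$.
It is $\xi$-invariant, and has no first integrals since the constants of $\C(x)$ are $\C$.
As $h$ is a unit on $X$, the same holds for $\partial$.
So there is a point of $X^\partial$ that is Zariski generic in $Z$ over $\C$.
By~($*$), $Z\subseteq Y_\tau\times W$ for some $\tau$, the functions $t,w_1,\dots,w_j$ form a transcendence basis of $\C(Z)$, and $h_1|_Z$ is algebraic over $\C(t)$.

The generic type of $\xi|_Z$ is minimal.
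If $j=0$, this is because $\dim Z=1$.
If $j\geq 1$, then $\C(Z)^{\alg}=\C(t,w)^{\alg}$ and $d'(h|_Z)=d'h_2$.
So $h|_Z$ is nonsplit and Proposition~\ref{nonsplitminimal} applies.

On $S$ the function $t$ has nonzero derivative, so it takes values outside $\C$.
Hence $\phi_\tau$ is defined on all of $S_\tau$, and being a first integral it maps into $T(\C)$.
Fix $c\in T(\C)$.
Away from finitely many values of $t$, the subvariety $\phi_\tau=c$ of $Y_\tau\times W$ has dimension at most $j+1$.
For $x\in S_\tau$ with $\phi_\tau(x)=c$, the locus $Z$ has dimension $j+1$, so it is one of the components of this subvariety.
The fibre therefore contains only finitely many types over $k(c)^{\alg}$, all minimal.
Apply Lemma~\ref{rm}(ii).
\end{proof}

Next we show, by induction on $m$, that
\begin{equation}
\label{upper}
\RM(S\times D)\leq r_0+m\quad\text{for all definable $D\subseteq\C^s$ of Morley rank $m$.}
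\end{equation}
We may assume that $D$ has degree one.
Let $(x,c)$ realise a global type in $S\times D$.
Its Morley rank is at most $r_0+m-1$ in each of the following cases.
\begin{itemize}
\item
$c$ is not generic in $D$. This is the induction hypothesis.
\item
$x$ does not realise $p$. By Claim~\ref{special} and Lemma~\ref{rm}(iii), the set $S_\tau\times D$ has rank at most $e+m+1=r_0+m-1$.
\item
$x$ realises a forking extension of $p$. Then $x$ is algebraic over the model, and the rank is at most $m$.
\end{itemize}
Since $p$ is orthogonal to $\C$, just one global type remains.
Lemma~\ref{rm}(ii) now gives~\eqref{upper}.

Finally, extend $\xi$ by zero to $X\times\mathbb A^s$.
Its generic type has order $n_0+s=n$ and $U$-rank $1+s=u$.
By~\eqref{upper} its Morley rank is at most $r_0+s=r$.
If $r_0=1$ then $r=u$ and equality follows.
If $r_0\geq 2$, apply Lemma~\ref{lower} to the subvarieties $Y_\tau\times W\times\mathbb A^s$.
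Each carries $e+s$ independent first integrals, so the Morley rank is at least $e+s+2=r$.
\end{proof}

In the smallest case the equations can be written down.

\begin{example}
\label{explicit}
Let
$$P:=\frac12\left(\frac1x+\frac1{x-1}+\frac1{x-t}\right)y^2-\left(\frac1t+\frac1{t-1}+\frac1{x-t}\right)y+\frac{x(x-1)}{2t(t-1)(x-t)}.$$
The generic type of the autonomous system
$$\delta t=(t+1)x,\qquad\delta x=(t+1)xy,\qquad\delta y=(t+1)xP,$$
in the unknowns $t,x,y$, is minimal and has Morley rank $2$.
\end{example}

\begin{proof}
The system is $h^{-1}\partial$, where $h=1/(x(t+1))$ and $(\partial t,\partial x,\partial y)=(1,y,P)$.
The vector field $\partial$ is Picard's case of the sixth Painlev\'e equation, which is the equation satisfied by the $x$-coordinate on $E^\sharp$; see~\cite{manin98}.
So up to a finite cover it is $(Y,\partial)$ with $e=0$.

The invariant differentials of $\widetilde E$ give a basis of $N$ in which $\nabla$ is the Gauss--Manin connection of the Legendre family (see~\cite{bp}).
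Its Galois group over $\C(t)^{\alg}$ is $\SL_2$.
Since $E^\sharp$ is orthogonal to $\C$, its generic point is independent from a fundamental matrix of solutions, so the Galois group over $K$ is still $\SL_2$.
Thus $N$ is simple, and $h$ is nonsplit provided that $d'h\notin\nabla N$.

In the basis $d'x,d'y$, the connection is defined over $\C(t,x,y)$ and regular along $t=-1$.
The vector $d'h=-x^{-2}(t+1)^{-1}d'x$ has a pole of order exactly one there.
As in the proof of Lemma~\ref{poles}, it is not in $\nabla N$.
So the type is minimal by Proposition~\ref{nonsplitminimal}.
Its Morley rank is $2$ by Lemma~\ref{lower}, applied to the images of the curves $Y_\tau$, and Proposition~\ref{constraint}.
\end{proof}

\bigskip
\section{Consequences for $\ccm$}
\label{ccm-section}

\noindent
We now apply Section~\ref{general} to compact complex manifolds.
Types are taken over the standard model, so they are the generic types of irreducible compact complex spaces; see~\cite{sat}.

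Let $F:=\QQ(\sqrt[3]{2})$, so that $F\otimes_\QQ\RR=\RR\times\CC$.
Let $\mathbf G$ be a connected linear algebraic group over $\QQ$ with $\mathbf G(\RR)$ compact, and put $G:=\mathbf G(\CC)$.
We view $\mathbf G(F)$ as a subgroup of $G$ through a non-real embedding of $F$, and write $\rho:\mathbf G(F)\to\mathbf G(\RR)$ for the homomorphism given by the real embedding.

\begin{fact}[see Chapters~4 and~7 of~\cite{pr}]
\label{arithmetic}
The group $\mathbf G(F)$ is dense in $\mathbf G(\RR)\times G$.
Every arithmetic subgroup $\Gamma\leq\mathbf G(F)$ is discrete and cocompact in $\mathbf G(\RR)\times G$, is commensurable with its $\mathbf G(F)$-conjugates, and has a torsion-free subgroup of finite index.
If $\mathbf G$ is semisimple then $\Gamma$ is Zariski dense in $\mathbf G$.
\end{fact}

The group $\mathbf G(\RR)\times G$ acts on $G$ by $(a,b)\cdot x=axb^{-1}$.
This action is by biholomorphisms, and is transitive with compact stabilisers.
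So a torsion-free arithmetic $\Gamma$ acts freely, properly and cocompactly by
$$\gamma\cdot x=\rho(\gamma)\,x\,\gamma^{-1}.$$
We denote the quotient, a compact complex manifold, by $M(\mathbf G,\Gamma)$.
Twisted quotients of this shape were studied by Ghys~\cite{ghys} as deformations of $\SL_2(\CC)/\Gamma$.
Any two choices of $\Gamma$ give manifolds with a common finite cover, so the Morley rank $r(\mathbf G)$ of the generic type depends only on $\mathbf G$.

\begin{lemma}
\label{nosubsheaf}
Let $n\geq 2$, $M=M(\SU_n,\Gamma)$, and $m=\dim M=n^2-1$.
\begin{itemize}
\item[(i)]
Every closed positive $(1,1)$-current on $M$ is zero. In particular $M$ contains no hypersurface.
\item[(ii)]
The tangent sheaf of $M$ has no coherent subsheaf of rank $s$ with $0<s<m$.
\end{itemize}
\end{lemma}

\begin{proof}
Here $G=\SL_n(\CC)$.
Trivialise its tangent bundle by right translations.
Then $(a,b)$ acts on the fibre $\mathfrak g=\mathfrak{sl}_n(\CC)$ by $\Ad(a)$.
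Fix an $\SU(n)$-invariant Hermitian product on $\mathfrak g$, and an orthonormal basis $\theta_1,\dots,\theta_m$ of right-invariant holomorphic $1$-forms.
The Hermitian form $\omega=\sqrt{-1}\sum\theta_i\wedge\overline{\theta_i}$ is invariant under $\SU(n)\times G$, and so descends to $M$.

We claim that $\omega^{m-1}$ is exact on $M$; for untwisted quotients this is due to Yachou~\cite{yachou}.
Up to a constant it equals $\sum\psi_i\wedge\overline{\psi_i}$, where $\psi_i$ is the product of the $\theta_j$ with $j\neq i$.
Each $\psi_i$ is closed, as $\mathfrak g$ is unimodular.
Since $H^{m-1}(\mathfrak g)\cong H^1(\mathfrak g)^*=0$, we have $\psi_i=d\alpha_i$ with $\alpha_i$ right-invariant.
So $\sum\psi_i\wedge\overline{\psi_i}$ has the right-invariant primitive $\sum\alpha_i\wedge\overline{\psi_i}$.
Averaging over left translations by $\SU(n)$ gives a primitive that descends to $M$.

If $\Theta$ is a closed positive $(1,1)$-current on $M$, its mass $\int\Theta\wedge\omega^{m-1}$ is therefore zero.
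This proves~(i).

A subsheaf of rank $s$ defines a meromorphic map $f$ from $G$ to the Grassmannian of $s$-planes in $\mathfrak g$, with $f(\gamma\cdot x)=\Ad(\rho(\gamma))f(x)$.
In Pl\"ucker coordinates, $f$ is given locally by a holomorphic map $\sigma$ to $\bigwedge^s\mathfrak g$ whose zero set has codimension at least two, and $\sigma$ is unique up to a unit.
The currents $dd^c\log\|\sigma\|^2$ glue to a closed positive current on $G$.
It descends to $M$ because $\Ad\circ\rho$ is unitary, and so it vanishes by~(i).
Away from the indeterminacy locus it is the pull-back of the Fubini--Study form.
Hence $f$ is constant, and its value is a subspace stable under $\Ad\rho(\Gamma)$.
But $\Gamma$ is Zariski dense, a property that does not depend on the embedding of $F$, and $\mathfrak g$ is simple.
So $s=0$ or $s=m$.
\end{proof}

Subvarieties, on the other hand, are supplied by subgroups.

\begin{lemma}
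\label{hecke}
If $\mathbf H$ is a proper connected $\QQ$-subgroup of $\mathbf G$, then $r(\mathbf G)>r(\mathbf H)$.
\end{lemma}

\begin{proof}
For $g\in\mathbf G(F)$, the group $\Gamma_g:=\mathbf H(F)\cap g^{-1}\Gamma g$ is a torsion-free arithmetic subgroup of $\mathbf H(F)$.
The map $x\mapsto\rho(g)xg^{-1}$ induces a holomorphic immersion
$$M(\mathbf H,\Gamma_g)\to M(\mathbf G,\Gamma).$$
Its image $Z_g$ is a proper irreducible subvariety.
As the immersion is finite-to-one, the generic type of $Z_g$ has Morley rank $r(\mathbf H)$.
Now $Z_g$ contains the class of $\rho(g)g^{-1}$, and by Fact~\ref{arithmetic} these points are dense in $G$.
So every nonempty Zariski open subset of $M(\mathbf G,\Gamma)$ meets some $Z_g$.
Apply Lemma~\ref{rm}(i).
\end{proof}

\begin{theorem}
\label{ccmtheorem}
For $n\geq 2$, the generic type of $M=M(\SU_n,\Gamma)$ is minimal and has Morley rank at least $n$.
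For the threefold obtained when $n=2$, the Morley rank is exactly $2$.
\end{theorem}

\begin{proof}
Let $a$ be generic in $M$ and let $c\in\acl(a)$.
Normalising $\loc(a,c)$ and taking the Stein factorisation of its projection to $M$, we get a finite cover $M'\to M$, with $M'$ normal, and a dominant meromorphic map $M'\to\loc(c)$.
As $M$ has no hypersurface, purity of the branch locus shows that the cover is unramified.
Since $\SL_n(\CC)$ is simply connected, $M'=M(\SU_n,\Gamma')$ for some $\Gamma'$ of finite index in $\Gamma$.
Lemma~\ref{nosubsheaf}(ii), applied to the sheaf of vectors tangent to the fibres of $M'\to\loc(c)$, shows that $\dim\loc(c)$ is $0$ or $\dim M$.
That is, $c\in\acl(\emptyset)$ or $a\in\acl(c)$.

By Corollary~\ref{criterion}, $\tp(a)$ is minimal or almost internal to the projective line.
In the latter case $M$ would be Moishezon (see~\cite[\S 4]{mp}), and so would contain a hypersurface.
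Hence $\tp(a)$ is minimal.

The manifolds $M(\operatorname{SO}_2,\Gamma)$ are curves, so $r(\operatorname{SO}_2)=1$.
Lemma~\ref{hecke}, applied along the chain $\operatorname{SO}_2<\SU_2<\dots<\SU_n$, gives $r(\SU_n)\geq n$.
When $n=2$, every proper subvariety of $M$ has dimension at most $1$.
Together with minimality, this shows that every global type in $M$ other than the generic one has Morley rank at most $1$.
Lemma~\ref{rm}(ii) gives $r(\SU_2)\leq 2$.
\end{proof}

\bigskip
\section{An aside on the K\"ahler case}
\label{aside}

\noindent
A compact K\"ahler manifold of dimension at least $2$ is simple exactly when its generic type is minimal.
That type has Morley rank $1$ exactly when the proper subvarieties of positive dimension have only finitely many maximal members.
Campana~\cite{campana} asks whether this always holds for simple K\"ahler manifolds.

Theorem~\ref{ccmtheorem} shows that finiteness does not follow from the absence of compact covering families alone, even in dimension three.
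Our construction cannot decide the K\"ahler case, since it depends on there being no nonzero closed positive $(1,1)$-current.
The abundance theorem announced in~\cite{openai}, with the minimal model program, is expected to reduce the question to irreducible symplectic varieties of algebraic dimension zero; see the discussion in~\cite{campana}.
We do not know the answer for those.

\end{document}
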